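\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dbar}{\bar d}
\newcommand{\D}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Typical stability of hyperbolic SRB measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every hyperbolic SRB measure of a $C^r$ generic diffeomorphism, $1<r\le\infty$, is stable, in any dimension and with no domination assumption. The measure has a continuation for every nearby diffeomorphism. The continuation has nearly the same statistics, entropy and Lyapunov exponents, and it attracts nearly all of the original stable basin. Up to a Bernoulli factor of small entropy, the two systems are isomorphic by a map that is close to the identity in measure. In every smooth finite-dimensional family the same holds at almost every parameter, along a set of perturbations of density one, and the basins converge in measure. Thus hyperbolic SRB measures typically have both the statistical stability of Ornstein and Weiss and the metric stability of basins conjectured by Palis.

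Applications concern conservative diffeomorphisms, the standard and H\'enon families, and ergodic toral automorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equations of a chaotic system are never known exactly, so one wants to know which of its features survive a small perturbation. Structural stability asks that the whole orbit structure survive. Smale \cite{Sm} showed that this property is not dense. Two probabilistic substitutes were later put forward. Both concern Sinai--Ruelle--Bowen (SRB) measures, which describe the orbits of a set of initial conditions of positive volume.

The first is due to Ornstein and Weiss \cite{OW}. They keep the demand for a conjugacy close to the identity. However, the conjugacy is only measurable, it must match the two invariant measures, and it may move a set of small measure far away. They established this kind of stability, after a small change of time scale, for Bernoulli flows such as hyperbolic attractors and dispersing billiards. The second substitute is part of the global conjecture of Palis \cite{Pa1,Pa2}. Besides the existence and finiteness of attractors with physical measures, the conjecture predicts the \emph{metric stability of their basins}: for almost all small perturbations in a generic finite-dimensional family, the basin of an attractor should nearly coincide, in volume, with a finite union of basins of the perturbed system.

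Outside uniform hyperbolicity, even the weak$^*$ continuity of SRB measures has been obtained one class at a time. The proofs use an inducing scheme with uniform constants \cite{AlV,ACF}, or a dominated splitting together with control of the central exponents \cite{An,AnV,DVY,COSY}. Some restriction is needed, since a hyperbolic SRB measure can be destroyed by arbitrarily small perturbations, even in the partially hyperbolic setting \cite{DVY}. The question raised by both programs is therefore about typical systems:
\[
\text{\it Existence of a hyperbolic SRB measure}
\quad\overset{?}{\Longrightarrow}\quad
\text{\it Its stability, for typical }f .
\]

We answer this question positively, for both the topological and the measure-theoretic meaning of ``typical''. The simplest form of the answer is the following.

\begin{theorem}\label{thm:first}
Let $M$ be a closed manifold and $1<r\le\infty$. There is a residual set of $f\in\Diff^r(M)$ with the following property. If $\mu$ is a hyperbolic SRB measure of $f$, then every $g$ sufficiently $C^r$ close to $f$ has a hyperbolic SRB measure $\mu_g$ such that, as $g\to f$,
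\begin{itemize}
\item $\mu_g$, its entropy and its Lyapunov exponents converge to those of $\mu$;
\item there are joinings $\lambda_g$ of $(f,\mu)$ and $(g,\mu_g)$ with $\int\dist(x,y)\,d\lambda_g\to0$.
\end{itemize}
\end{theorem}

Only $f$ is required to be generic, while the perturbation $g$ is arbitrary. In particular, the set of diffeomorphisms that have a hyperbolic SRB measure is the union of an open set and a meagre set. The full statements below also cover basins, measurable conjugacies and arbitrary families.

\subsection{Main results}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d\ge2$, $m$ is its normalized volume, and $0<\alpha\le1$. We write $\|f\|_{1+\alpha}$ for the largest of the supremum norms and $\alpha$-H\"older constants of $Df$ and $Df^{-1}$. The set
\[
\D_\Upsilon=\{f\in\Diff^{1+\alpha}(M):\|f\|_{1+\alpha}\le\Upsilon\}
\]
is always given the $C^1$ topology, in which it is compact. A \emph{family} $(f_t)_{t\in T}$ is a map from a metrizable space $T$ to $\Diff^{1+\alpha}(M)$ that is continuous in the $C^1$ topology and has $\|f_t\|_{1+\alpha}$ locally bounded. For a suitable $\alpha$, examples are $\Diff^r(M)$ with $r>1$, its volume-preserving and symplectic subspaces, and all smooth finite-dimensional families.

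For an $f$-invariant probability $\mu$, let $h(f,\mu)$ be its entropy and $\lambda_1\ge\dots\ge\lambda_d$ its Lyapunov exponents. Put
\[
S_l(f,\mu)=\int\sum_{i\le l}\lambda_i\,d\mu,\qquad
\Lambda(f,\mu)=\int\sum_i\max\{\lambda_i,0\}\,d\mu .
\]
By a \emph{hyperbolic SRB measure} we mean an ergodic measure that has a positive exponent, has no zero exponent, and has absolutely continuous conditional measures on unstable manifolds. Such a measure is Bernoulli up to a finite \emph{period} \cite{L}.

The \emph{basin} $B(\mu)$ is the set of $x$ with $\frac1n\sum_{i<n}\delta_{f^ix}\to\mu$. The \emph{stable basin} is the part of it that is attracted by typical orbits. Precisely, let
\[
W^s(x)=\Big\{y:\limsup_{n\to\infty}\tfrac1n\log\dist(f^nx,f^ny)<0\Big\},\qquad
W^s(\Gamma)=\bigcup_{x\in\Gamma}W^s(x).
\]
Among the Borel sets $\Gamma$ with $\mu(\Gamma)=1$, choose one that minimizes $m(W^s(\Gamma))$, by intersecting a minimizing sequence. Set $B^s(\mu)=W^s(\Gamma)$. Modulo volume zero, this set is contained in $W^s(\Gamma')$ for every $\Gamma'$ of full measure, and hence in $B(\mu)$. For a hyperbolic SRB measure it has positive volume \cite{Pe,PS}.

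Ornstein's distance between two systems on $M$ is
\[
\dbar\big((f,\mu),(g,\nu)\big)=\inf_\lambda\int\dist(x,y)\,d\lambda(x,y),
\]
where $\lambda$ runs over the joinings, that is, the $f\times g$-invariant probabilities with marginals $\mu$ and $\nu$. For ergodic systems, a small distance means that typical orbits of each system shadow typical orbits of the other, with a small average error over infinite time.

Entropy varies under perturbation, even among Anosov diffeomorphisms, and in discrete time this cannot be corrected by rescaling time. We therefore use the following form of the congruence of Ornstein and Weiss.

\begin{definition}[Congruence]
Let $h(f,\mu)\le h(g,\nu)<h(f,\mu)+\eps$. Let $(\sigma,\beta)$ be a Bernoulli shift of entropy $h(g,\nu)-h(f,\mu)$, which is a single point if the entropies agree. The two systems are \emph{$\eps$-congruent} if there is an isomorphism $\Phi$ from $(f\times\sigma,\mu\times\beta)$ to $(g,\nu)$ such that
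\[
(\mu\times\beta)\{(x,w):\dist(\Phi(x,w),x)\ge\eps\}<\eps .
\]
If $h(g,\nu)<h(f,\mu)$, the roles of the two systems are exchanged.
\end{definition}

\begin{definition}[Stability]\label{def:stable}
Let $\mu$ be a hyperbolic SRB measure of $f_{t_0}$ and let $t_0\in A\subset T$. We say that $\mu$ is \emph{stable along $A$} if each $f_t$, $t\in A$, has a hyperbolic SRB measure $\mu_t$ with the same period as $\mu$, with $\mu_{t_0}=\mu$, such that the following hold as $t\to t_0$ in $A$.
\begin{enumerate}
\item[(a)] $\mu_t\to\mu$ in the weak$^*$ topology, and the entropy and all Lyapunov exponents of $\mu_t$ converge to those of $\mu$.
\item[(b)] $m\big(B^s(\mu)\setminus B(\mu_t)\big)\to0$.
\item[(c)] $\dbar\big((f_t,\mu_t),(f_{t_0},\mu)\big)\to0$. Moreover, for each $\eps>0$ the two systems are $\eps$-congruent once $t$ is close enough to $t_0$.
\end{enumerate}
\end{definition}

Basins of distinct measures are disjoint, so (b) determines $\mu_t$ for $t$ near $t_0$. We call $\mu_t$ the \emph{continuation} of $\mu$.

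\subsubsection{Generic parameters}

\begin{theorem}\label{thm:generic}
For every family $(f_t)_{t\in T}$ there is a residual set of $t_0\in T$ such that each hyperbolic SRB measure of $f_{t_0}$ is stable along a neighborhood of $t_0$.
\end{theorem}

Theorem~\ref{thm:first} is the case $T=\Diff^r(M)$.

\begin{remark}
Andersson \cite{An} proved generic weak$^*$ stability for diffeomorphisms with mostly contracting center. Avila and Bochi \cite{AB} proved that the ergodic decomposition of volume and its Lyapunov spectrum vary continuously at generic conservative diffeomorphisms. Talebi \cite{Ta} related the convergence of empirical measures to statistical stability by a category argument. We also use Baire's theorem. The additional difficulty is that an SRB measure must be \emph{produced} for every nearby map, with neither an invariant volume nor an invariant bundle to start from.
\end{remark}

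\subsubsection{Almost every parameter}

In some families, such as the H\'enon family, chaotic attractors are expected to occupy a meagre set of parameters of positive measure. The relevant statement is then the following one.

\begin{theorem}\label{thm:ae}
Let $(f_t)_{t\in T}$ be a family with $T$ open in $\mathbb R^p$. For Lebesgue almost every $t_0\in T$, each hyperbolic SRB measure $\mu$ of $f_{t_0}$ is stable along a set $A$ of Lebesgue density one at $t_0$. Moreover,
\begin{equation}\label{eq:twosided}
m\big(B(\mu_t)\,\triangle\,B(\mu)\big)\to0\qquad\text{as }t\to t_0,\ t\in A.
\end{equation}
\end{theorem}

\begin{remark}
Formula \eqref{eq:twosided} is Palis's metric stability for hyperbolic SRB measures, with ``almost all small perturbations'' read as density one. A single continuation suffices, and the family need not be generic. We prove nothing about the other parts of his conjecture: the existence and finiteness of physical measures, and stability under random noise. Nor do we prove the persistence of SRB measures that have a zero exponent.
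\end{remark}

\subsubsection{A criterion for convergence in Ornstein's distance}

Part (c) of Definition~\ref{def:stable} comes from the next result, which requires neither hyperbolicity nor typicality.

\begin{theorem}\label{thm:criterion}
Let $f_n\to f$ in $\D_\Upsilon$. Let $\mu_n$ be $f_n$-invariant probabilities, and let $\mu$ be an $f$-invariant probability such that $(f,\mu)$ is Bernoulli.
\begin{enumerate}
\item[(i)] If $\mu_n\to\mu$, $h(f_n,\mu_n)\to h(f,\mu)$ and $\Lambda(f_n,\mu_n)\to\Lambda(f,\mu)$, then
\begin{equation}\label{eq:dbar}
\dbar\big((f_n,\mu_n),(f,\mu)\big)\to0.
\end{equation}
\item[(ii)] If $h(f,\mu)=\Lambda(f,\mu)$, then \eqref{eq:dbar} holds if and only if $\mu_n\to\mu$ and $h(f_n,\mu_n)\to h(f,\mu)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The passage from convergence of entropy to convergence in $\dbar$ is Ornstein's, and it is the method of \cite{OW}. To use it, one must exclude that the entropy of $\mu_n$ escapes to smaller and smaller scales. For $C^\infty$ convergence this is excluded by Newhouse's estimate \cite{N}. That convergence of Lyapunov sums controls the entropy of $C^{1+\alpha}$ diffeomorphisms in every dimension was shown in \cite{CPE}. We use this principle in the uniform form obtained by Luo and Yang \cite{LuY}.
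\end{remark}

\subsection{Applications and examples}\label{sec:appl}

The statements of this subsection are proved in Section~\ref{sec:proofs}.

\subsubsection{Metric stability under all perturbations}

If sinks and hyperbolic SRB measures attract almost every orbit of a generic diffeomorphism, then no perturbation has to be discarded in \eqref{eq:twosided}.

\begin{proposition}\label{prop:palis}
Let $t_0$ belong to the residual set of Theorem~\ref{thm:generic}. Suppose that almost every point lies in the basin of a hyperbolic periodic sink of $f_{t_0}$ or in the stable basin of a hyperbolic SRB measure. Then each of these measures $\mu$ satisfies $m(B(\mu_t)\triangle B(\mu))\to0$ as $t\to t_0$.
\end{proposition}

\subsubsection{Conservative diffeomorphisms}

The \emph{Pesin region} of a volume-preserving diffeomorphism is the set of points with no zero exponent. Modulo volume zero, it is a countable union of ergodic components $C$ of positive volume \cite{Pe}. Each normalized restriction $m_C$ is a hyperbolic SRB measure.

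\begin{proposition}\label{prop:cons}
Suppose that every $f_t$ preserves $m$, and let $t_0$ be as in Theorem~\ref{thm:generic} or Theorem~\ref{thm:ae}. For each component $C$ of the Pesin region of $f_{t_0}$, the continuation of $m_C$ is $m_{C_t}$, where $C_t$ is a single ergodic component of $f_t$. Moreover, $m(C_t\triangle C)\to0$ as $t\to t_0$ along the set given by the theorem.
\end{proposition}

On a surface, the Pesin region is the whole set of points with a positive exponent. So every component of the chaotic sea is stable in the sense of Ornstein and Weiss, both for $C^r$ generic area-preserving diffeomorphisms and, along a set of density one, for almost every parameter of the standard family.

\subsubsection{H\'enon maps}

Let $H_{a,b}(x,y)=(1-ax^2+y,bx)$ with $b\ne0$. Weak$^*$ stability within the Benedicks--Carleson parameters was proved in \cite{ACF}. The next statement needs neither a small Jacobian nor any information on how the measure was obtained.

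\begin{proposition}\label{prop:henon}
Let $D$ be a smooth closed disc in the plane, and let $T$ be an open set of parameters with $H_{a,b}(D)\subset\operatorname{int}D$. For almost every $(a,b)\in T$, each hyperbolic SRB measure in $D$ is stable along a set of density one and satisfies \eqref{eq:twosided}. Here all basins are intersected with $D$.
\end{proposition}

\subsubsection{Toral automorphisms and dominated splittings}

\begin{proposition}\label{prop:dom}
Let $f_n\to f$ in $\D_\Upsilon$ be volume preserving, with $(f,m)$ Bernoulli. Then $\dbar((f_n,m),(f,m))\to0$ if and only if $h(f_n,m)\to h(f,m)$. Both hold if $f$ has a dominated splitting $TM=E\oplus F$ such that, almost everywhere, the exponents along $E$ are nonnegative and those along $F$ are nonpositive. In particular, both hold for every ergodic toral automorphism $f$.
\end{proposition}

\bigskip
\noindent{\bf Strategy of proof}
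\smallskip

\begin{enumerate}
\item We consider SRB measures that give mass at least $c$ to a small piece of a fixed Pesin block. A limit of such measures need not be SRB. We show that it still has one hyperbolic SRB component of weight at least $c$. Prescribing returns to the piece at two consecutive times forces this component to be Bernoulli.
\item This information is recorded by countably many closed sets of parameters. A typical parameter is an interior point, or a density point, of each of these sets that contains it. So nearby maps have invariant measures that are close to $\mu$, have almost the same Lyapunov sums, and contain an SRB component of weight at least $c$. Since $\mu$ is ergodic and $c$ is fixed, this component converges to $\mu$ together with its exponents.
\item Convergence of the exponents keeps the entropy at a fixed scale. Ornstein's theory then gives joinings near the diagonal, and these can be approximated by isomorphisms.
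\end{enumerate}

\bigskip
\noindent{\bf Organization of the paper}
\smallskip

Section~\ref{sec:pesin} recalls the Pesin theory that we need and studies limits of SRB measures. Section~\ref{sec:dbar} proves Theorem~\ref{thm:criterion} and constructs the congruences. Theorems~\ref{thm:generic} and~\ref{thm:ae} are proved in Section~\ref{sec:typical}, and the applications in Section~\ref{sec:proofs}.

\section{Pesin blocks and limits of SRB measures}\label{sec:pesin}

We use the formulas
\begin{equation}\label{eq:inf}
S_l(f,\mu)=\inf_{q\ge1}\frac1q\int\log\|{\wedge^l}Df^q\|\,d\mu,\qquad
\Lambda(f,\mu)=\inf_{q\ge1}\frac1q\int\phi^f_q\,d\mu,
\end{equation}
where $\phi_q^f=\max_l\log^+\|{\wedge^l}Df^q\|$ and both infima are limits. They show that $S_l$ and $\Lambda$, which are affine in $\mu$, are jointly upper semi-continuous in $(f,\mu)$ for the $C^1$ and weak$^*$ topologies. Ruelle's inequality \cite{Ru} states that $h\le\Lambda$.

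\subsection{Pesin blocks}

Consider the countable set of parameters $\omega=(\Upsilon,u,\chi,K)$, where $\Upsilon,K\in\mathbb N$, $1\le u\le d-1$, and $\chi>0$ is rational. For each $(\Upsilon,\chi)$ fix $\kappa>0$ small enough for Pesin's constructions in $\D_\Upsilon$. For $f\in\D_\Upsilon$, the \emph{block} $P_\omega(f)$ is the set of $x$ with a splitting $T_xM=E^u\oplus E^s$, $\dim E^u=u$, whose images $E^*_n=Df^nE^*$ satisfy
\[
\|Df^j|E^s_n\|,\ \|Df^{-j}|E^u_n\|\le Ke^{\kappa|n|-\chi j},\qquad
\angle(E^u_n,E^s_n)\ge K^{-1}e^{-\kappa|n|}
\]
for all $n\in\mathbb Z$ and $j\ge0$. Every hyperbolic SRB measure of $f$ \emph{charges} (gives positive mass to) some block. Conversely, for any invariant measure, almost every point of $P_\omega(f)$ has $u$ positive and $d-u$ negative exponents.

The following facts are standard; see \cite{Pe,PS} and \cite[Chapters 7 and 8]{BP}. Their constants depend on $f$ only through $\Upsilon$. For the continuity with respect to $f$, see also \cite[Section 2.4]{CPE}. We write $W^u(x)$ for the set $W^s(x)$ of $f^{-1}$, and \emph{leaf volume} means the $u$-dimensional Hausdorff measure $\cH^u$.

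\begin{enumerate}
\item[(P1)] The set $\{(f,x):f\in\D_\Upsilon,\ x\in P_\omega(f)\}$ is compact, and the splitting is continuous on it.

\item[(P2)] Each $x\in P_\omega(f)$ has closed discs $W^u_\loc(f,x)\subset W^u(x)$ and $W^s_\loc(f,x)\subset W^s(x)$. They are exponential images of graphs of small slope over balls in $E^u$ and $E^s$, whose radius depends only on $\omega$. They vary continuously with $(f,x)$ in the $C^1$ topology. There is $C=C(\omega)$ such that, for $y,z\in W^u_\loc(f,x)$,
\[
C^{-1}\le\Delta(y,z):=\prod_{n\ge1}\frac{J^u(f^{-n}z)}{J^u(f^{-n}y)}\le C,
\]
where $J^u$ is the Jacobian of $f$ along the iterates of the disc.

\item[(P3)] For any invariant measure, almost every $x\in\bigcup_nf^nP_\omega(f)$ has the following properties. The set $W^u(x)$ is an injectively immersed $u$-manifold. If $x\in P_\omega(f)$, then $W^u_\loc(f,x)$ is a closed disc neighborhood of $x$ in it. If $y\in W^s(x)$, then $f^ny\in W^s_\loc(f,f^nx)$ for all large $n$ with $f^nx\in P_\omega(f)$.

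\item[(P4)] There is $\rho=\rho(\omega)>0$ with the following property. Let $Q\subset P_\omega(f)$ be compact with $\diam Q\le\rho$. For $x,y\in Q$, the discs $W^s_\loc(f,y)$ and $W^u_\loc(f,x)$ meet transversally in exactly one point $[y,x]$. The stable discs form an absolutely continuous lamination: if $Q'\subset Q$ is Borel and $\bigcup_{y\in Q'}W^s_\loc(f,y)$ meets $W^u_\loc(f,x)$ in zero leaf volume for one $x\in Q$, then it does so for every $x\in Q$, and it has zero volume in $M$.
\end{enumerate}

We also need three facts on SRB measures \cite{LS,L,LY}; see \cite{Br} for the reduction of the regularity in \cite{LY} to $C^{1+\alpha}$.

\begin{enumerate}
\item[(S1)] An invariant measure with a positive exponent almost everywhere has absolutely continuous conditional measures on unstable manifolds if and only if $h=\Lambda$. By Ruelle's inequality, this property passes to almost every ergodic component.

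\item[(S2)] Let $\nu$ be a hyperbolic SRB measure. For $\nu$-almost every $x$, the basin $B(\nu)$ has full leaf volume in $W^u(x)$. If a Borel set $L$ is measurably partitioned into relatively compact open discs of unstable manifolds, then the conditional measures of $\nu|_L$ have densities $\varrho$ with $\varrho(y)/\varrho(z)=\Delta(y,z)$.

\item[(S3)] A hyperbolic SRB measure of period $k$ has the form $\frac1k\sum_{i<k}f^i_*\nu^0$. The \emph{pieces} $f^i_*\nu^0$ are mutually singular, and each is a Bernoulli hyperbolic SRB measure of $f^k$.
\end{enumerate}

The density formula in (S2) is usually stated for an increasing partition $\xi$ subordinate to the unstable manifolds \cite[Corollary 6.1.4]{LY}. It passes to $L$ because, for almost every $x$, each compact subset of $W^u(x)$ lies in the atom $(f^n\xi)(x)$ for large $n$.

\subsection{Uniqueness on a small piece of a block}

The next lemma is Hopf's argument, as used in \cite{Pe,L,HHTU}.

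\begin{lemma}\label{lem:hopf}
Let $f\in\D_\Upsilon$, let $Q\subset P_\omega(f)$ be compact with $\diam Q\le\rho(\omega)$, and let $j\ge1$. At most one hyperbolic SRB measure of $f^j$ charges $Q$. If $\nu$ is such a measure, then almost every point of $\bigcup_{y\in Q}W^s_\loc(f,y)$ is in the basin of $\nu$ for $f^j$.
\end{lemma}

\begin{proof}
The maps $f$ and $f^j$ have the same invariant manifolds. Basins below refer to $f^j$; they are saturated by the sets $W^s$.

By (S2) there is $x\in Q$ such that $B(\nu)$ has full leaf volume in $W^u_\loc(f,x)$. Put $Q'=\{y\in Q:[y,x]\notin B(\nu)\}$. By (P4), the union of the stable discs through $Q'$ has zero volume, and it meets each $W^u_\loc(f,x')$, $x'\in Q$, in zero leaf volume. The stable discs through $Q\setminus Q'$ lie in $B(\nu)$. This proves the second claim.

Let $\nu'$ be a hyperbolic SRB measure of $f^j$ that charges $Q$. The points of $Q\cap B(\nu')$ that satisfy (P3) meet some unstable manifold in positive leaf volume. This intersection is covered by countably many discs $W^u_\loc(f,x')$ with $x'\in Q$. So $Q\cap B(\nu')$ has positive leaf volume in one such disc, and therefore contains a point outside $Q'$. That point is in both basins, whence $\nu'=\nu$.
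\end{proof}

\subsection{Limits of SRB measures}

A limit of SRB measures is SRB when the Lyapunov sums converge and the limit has constant unstable dimension \cite{CPE}. Here we need a statement with no assumption on the exponents. Only the part of the limit that comes from a fixed block will be SRB. Limits of this kind were studied under domination in \cite{CMY}; see \cite{BO} for a related existence criterion.

\begin{proposition}\label{prop:limit}
Let $g_n\to g$ in $\D_\Upsilon$, and let $\nu_n$ be hyperbolic SRB measures of $g_n$. Suppose that $\nu_n\to\nu$ and $\nu_n|_{P_\omega(g_n)}\to\zeta$. Then there is a $g$-invariant Borel set $Y$ such that $\zeta\le\nu|_Y$ and almost every ergodic component of $\nu|_Y$ is a hyperbolic SRB measure.
\end{proposition}

\begin{proof}
Clearly $\zeta\le\nu$, and by (P1) the measure $\zeta$ is carried by $P_\omega(g)$. Call a Borel set $N$ \emph{$u$-null} if $\cH^u(N\cap W^u(x))=0$ for every $x\in M$, where $W^u$ refers to $g$.

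\smallskip
\emph{Step 1: $\zeta$ vanishes on $u$-null sets.}
Fix $a\in P_\omega(g)$. By (P1) and (P2), we can choose a small open ball $D\subset E^u(a)$ centered at $0$ and an open neighborhood $V$ of $a$ as follows. Let $g'=g$, or $g'=g_n$ with $n$ large, and let $x\in P_\omega(g')\cap\overline V$. Then the part of $W^u_\loc(g',x)$ over $\overline D$ lies in the interior of this disc, and it is the image under $\exp_a$ of the graph of a $1$-Lipschitz map
\[
\psi_{g',x}:\overline D\to E^s(a).
\]
This map depends continuously on $(g',x)$, and the \emph{plaque} $\{\exp_a(v+\psi_{g',x}(v)):v\in D\}$ contains $x$. All these maps lie in one space $\Psi$ of uniformly bounded $1$-Lipschitz maps, which is compact for uniform convergence.

Choose a $\sigma$-compact set $\Gamma_n\subset P_\omega(g_n)\cap V$ of points satisfying (P3), with $\nu_n(\Gamma_n)=\nu_n(P_\omega(g_n)\cap V)$. Let $L_n$ be the union of the plaques of the points of $\Gamma_n$. Two such plaques that meet are open subsets of the same unstable manifold. The set where their graphs agree is then open and closed in $D$, so they coincide. Hence the plaques form a measurable partition of the $\sigma$-compact set $L_n$. Let $\theta_n$ be the quotient measure of $\nu_n|_{L_n}$, regarded as a measure of mass at most $1$ on $\Psi$.

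By (S2) and (P2), the conditional measure on each plaque is at most $C_1$ times the image of Lebesgue measure on $D$, with $C_1$ independent of $n$. So for every continuous $\varphi\ge0$ supported in $V$,
\[
\int_{P_\omega(g_n)}\varphi\,d\nu_n\le\int_{L_n}\varphi\,d\nu_n
\le C_1\int_\Psi\int_D\varphi\big(\exp_a(v+\psi(v))\big)\,dv\,d\theta_n(\psi).
\]
Pass to a subsequence with $\theta_n\to\theta$. By (P1) and (P2), $\theta$ is carried by the compact set $\{\psi_{g,x}:x\in P_\omega(g)\cap\overline V\}$. In the limit we obtain, for every Borel set $N$,
\[
\zeta(N\cap V)\le C_1\int_\Psi\mathrm{Leb}\{v\in D:\exp_a(v+\psi(v))\in N\}\,d\theta(\psi).
\]
The plaque of $\psi_{g,x}$ lies in $W^u(x)$. So the right side vanishes when $N$ is $u$-null. Finitely many sets $V$ cover $P_\omega(g)$, and Step 1 follows.

\smallskip
\emph{Step 2: construction of $Y$.}
The class of $u$-null sets is closed under countable unions and under $g^{\pm1}$. Hence it contains an invariant set $N_*$ of maximal $\nu$-measure. Put
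\[
Y=\Big(\bigcup_{n\in\mathbb Z}g^nP_\omega(g)\Big)\setminus N_*.
\]
By Step 1, $\zeta\le\nu|_Y$. We may assume $\nu(Y)>0$. The invariant measure $\nu|_Y$ has $u$ positive and $d-u$ negative exponents almost everywhere. By maximality of $N_*$, it vanishes on all $u$-null sets.

Take a measurable partition $\xi$ subordinate to the unstable manifolds of $\nu|_Y$ \cite{LS}, with conditional measures $\nu^\xi_x$. After discarding a null set of atoms, each atom has nonempty interior in its unstable manifold. Each unstable manifold then contains only countably many atoms. Let $N$ be the set of points $x$ in these atoms with
\[
\limsup_{r\to0}r^{-u}\,\nu^\xi_x(B(x,r))=\infty .
\]
For any finite measure, the set where the upper $u$-density is infinite is $\cH^u$-null, and off this set the measure is absolutely continuous with respect to $\cH^u$ \cite[Theorem 6.9]{Ma}. The first fact shows that $N$ is $\cH^u$-null in each atom. So every Borel subset of $N$ is $u$-null, and $\nu|_Y(N)=0$. The second fact now shows that almost every $\nu^\xi_x$ is absolutely continuous. By (S1), almost every ergodic component of $\nu|_Y$ is a hyperbolic SRB measure.
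\end{proof}

Given $\omega$ and a closed ball $B$ of diameter at most $\rho(\omega)$, we write, for $g\in\D_\Upsilon$,
\[
Q(g)=P_\omega(g)\cap B,\qquad Q_j(g)=Q(g)\cap g^{-j}Q(g).
\]

\begin{proposition}\label{prop:component}
Let $g_n\to g$ in $\D_\Upsilon$, and let $\nu_n\to\nu$ be hyperbolic SRB measures of $g_n$. Suppose that there are $c>0$ and $J\ge1$ with
\[
\nu_n(Q_j(g_n))\ge c\qquad\text{for }j=J,\,J+1\text{ and all }n.
\]
Then $g$ has a unique hyperbolic SRB measure $\mu_g$ that charges $Q(g)$. This measure is Bernoulli, and $\nu\ge c\,\mu_g$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which $\nu_n|_{P_\omega(g_n)}\to\zeta$ and $\nu_n|_{Q_j(g_n)}\to\zeta_j$ for $j=J,J+1$. Each $\zeta_j$ has mass at least $c$ and, by (P1), is carried by $Q_j(g)$. With $Y$ as in Proposition~\ref{prop:limit}, we have $\zeta_j\le\zeta\le\nu|_Y$. Hence $\nu(Y\cap Q_j(g))\ge c$.

By Lemma~\ref{lem:hopf}, the ergodic components of $\nu|_Y$ that charge $Q(g)$ all equal one measure $\mu_g$. If $w$ is its weight in $\nu|_Y$, then $w\,\mu_g(Q_j(g))\ge c$. Thus $w\ge c$, and $\mu_g$ charges $Q_J(g)$ and $Q_{J+1}(g)$.

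Let $k$ be the period of $\mu_g$. By Lemma~\ref{lem:hopf} for $g^k$, exactly one piece $\mu^0$ of $\mu_g$ charges $Q(g)$. For $j=J,J+1$ it charges $Q_j(g)$, so the piece $g^j_*\mu^0$ charges $Q(g)$ and must equal $\mu^0$. Therefore $k$ divides both $J$ and $J+1$. So $k=1$, and $\mu_g$ is Bernoulli by (S3).
\end{proof}

\section{Convergence in Ornstein's distance}\label{sec:dbar}

\subsection{Entropy of a fixed partition}

We quote the estimate of Luo and Yang.

\begin{theorem}[{\cite[Theorem B]{LuY}}]\label{thm:LuY}
Given $\alpha$ and $\Upsilon$, there are $\eps_q>0$ and $\delta_q\to0$ with the following property. For every $q\ge1$, every $f\in\D_\Upsilon$, every $f$-invariant probability $\mu$, and every finite partition $\cP$ of diameter less than $\eps_q$,
\[
h(f,\mu)\le h(f,\mu,\cP)+\frac1\alpha\Big(\frac1q\int\phi^f_q\,d\mu-\Lambda(f,\mu)\Big)+\delta_q .
\]
\end{theorem}

Let $\cP$ be a finite partition with $\mu(\partial\cP)=0$, and write $\cP^l_f=\bigvee_{i<l}f^{-i}\cP$. If $f_n\to f$ uniformly and $\mu_n\to\mu$, then the $\mu_n$-measure of each atom of $\cP^l_{f_n}$ converges to the $\mu$-measure of the corresponding atom of $\cP^l_f$.

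\begin{lemma}\label{lem:partition}
Under the assumptions of Theorem~\ref{thm:criterion}(i), every finite partition $\cP$ with $\mu(\partial\cP)=0$ satisfies $h(f_n,\mu_n,\cP)\to h(f,\mu,\cP)$.
\end{lemma}

\begin{proof}
Since $h(f,\mu,\cP)=\inf_l\frac1lH_\mu(\cP^l_f)$, we have $\limsup h(f_n,\mu_n,\cP)\le h(f,\mu,\cP)$.

Fix $\eta>0$. By \eqref{eq:inf}, there is $q$ with
\[
\frac1\alpha\Big(\frac1q\int\phi^f_q\,d\mu-\Lambda(f,\mu)\Big)+\delta_q<\eta.
\]
The same inequality holds for $(f_n,\mu_n)$ when $n$ is large, because $\phi_q^{f_n}\to\phi^f_q$ uniformly and the Lyapunov sums converge. Take a finite refinement $\mathcal R$ of $\cP$ with diameter less than $\eps_q$ and $\mu(\partial\mathcal R)=0$. Theorem~\ref{thm:LuY} and the convergence of the entropies give
\begin{equation}\label{eq:fine}
\liminf_n h(f_n,\mu_n,\mathcal R)\ge h(f,\mu)-\eta\ge h(f,\mu,\mathcal R)-\eta .
\end{equation}
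By subadditivity, $h(f,\mu,\mathcal R)-h(f,\mu,\cP)=\inf_l\frac1lH_\mu(\mathcal R_f^l\mid\cP_f^l)$, and likewise for $(f_n,\mu_n)$. Hence
\[
\limsup_n\big(h(f_n,\mu_n,\mathcal R)-h(f_n,\mu_n,\cP)\big)\le h(f,\mu,\mathcal R)-h(f,\mu,\cP).
\]
Subtracting this from \eqref{eq:fine} gives $\liminf h(f_n,\mu_n,\cP)\ge h(f,\mu,\cP)-\eta$.
\end{proof}

\subsection{Proof of the criterion}

For shift-invariant probabilities $p,p'$ on a finite alphabet, let $\dbar_0(p,p')$ be the least probability, over all joinings, that the symbols at time $0$ differ. Ornstein proved that every finite-valued factor $p$ of a Bernoulli system is \emph{finitely determined} \cite{O}. This means that if $p_n$ are ergodic, $p_n\to p$ and $h(p_n)\to h(p)$, then $\dbar_0(p_n,p)\to0$.

The ergodicity of $p_n$ can be dropped. Indeed, $p$ is an extreme point, so the ergodic decompositions $\tau_n$ of $p_n$ converge to the Dirac mass at $p$. Entropy is bounded and upper semi-continuous on the shift, and its $\tau_n$-average tends to $h(p)$. So it tends to $h(p)$ in $\tau_n$-probability. Therefore $\dbar_0(\cdot,p)\to0$ in $\tau_n$-probability. This function is bounded, convex and lower semi-continuous, so Jensen's inequality gives $\dbar_0(p_n,p)\to0$.

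\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
(i) Let $\cP$ be a finite partition with $\mu(\partial\cP)=0$. Let $p_n$ and $p$ be the laws of the $\cP$-itineraries under $(f_n,\mu_n)$ and $(f,\mu)$. Then $p_n\to p$, and $h(p_n)\to h(p)$ by Lemma~\ref{lem:partition}. Hence $\dbar_0(p_n,p)\to0$.

Extend an optimal joining of $p_n$ and $p$, relatively independently, to a joining $\lambda_n$ of $(f_n,\mu_n)$ and $(f,\mu)$. Then
\[
\int\dist\,d\lambda_n\le\diam\cP+\dbar_0(p_n,p)\diam M .
\]
Since $\diam\cP$ can be taken arbitrarily small, \eqref{eq:dbar} follows.

(ii) Whenever $\mu_n\to\mu$, Ruelle's inequality and upper semi-continuity give
\begin{equation}\label{eq:chain}
\limsup_nh(f_n,\mu_n)\le\limsup_n\Lambda(f_n,\mu_n)\le\Lambda(f,\mu)=h(f,\mu).
\end{equation}
If also $h(f_n,\mu_n)\to h(f,\mu)$, then $\Lambda(f_n,\mu_n)\ge h(f_n,\mu_n)$ converges to $\Lambda(f,\mu)$, and (i) applies.

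Conversely, let $\lambda_n$ be joinings with $\int\dist\,d\lambda_n\to0$. Then $\mu_n\to\mu$. If $\mu(\partial\cP)=0$, the $\lambda_n$-probability that the two coordinates lie in different atoms of $\cP$ tends to $0$. Entropy is $\dbar_0$-continuous, so $h(f_n,\mu_n,\cP)\to h(f,\mu,\cP)$. Letting $\diam\cP\to0$ gives $\liminf h(f_n,\mu_n)\ge h(f,\mu)$. Now \eqref{eq:chain} completes the proof.
\end{proof}

\subsection{From joinings to isomorphisms}

We use the Burton--Rothstein form of Ornstein's isomorphism theorem \cite{BKS,DS}: \emph{for two Bernoulli systems of the same finite entropy, the joinings given by isomorphisms are dense among the ergodic joinings.} The topology is that of convergence on products of measurable sets. Thus the integral of $\dist$ is a continuous function of the joining.

\begin{lemma}\label{lem:congruence}
Let $f,g\in\D_\Upsilon$, and let $\mu,\nu$ be hyperbolic SRB measures of $f,g$ with the same period $k$. Let $\mu^0,\nu^0$ be pieces of $\mu,\nu$, and set
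\[
\delta=\Upsilon^k\,\dbar\big((f^k,\mu^0),(g^k,\nu^0)\big)+\max_{0\le i<k}\sup_x\dist(f^ix,g^ix).
\]
Then $\dbar((f,\mu),(g,\nu))\le\delta$. If $\delta<\eps^2$ and $|h(f,\mu)-h(g,\nu)|<\eps$, the two systems are $\eps$-congruent.
\end{lemma}

\begin{proof}
By symmetry, assume $h(f,\mu)\le h(g,\nu)$. Let $(\sigma,\beta)$ be a Bernoulli shift whose entropy is the difference, and put $F=f\times\sigma$. Then $(F^k,\mu^0\times\beta)$ and $(g^k,\nu^0)$ are Bernoulli and have equal entropy.

Almost every ergodic component of a joining of two ergodic systems is a joining. So $\dbar((f^k,\mu^0),(g^k,\nu^0))$ is attained by an ergodic joining $\lambda$. Since $(\sigma^k,\beta)$ is weakly mixing, $\lambda\times\beta$ is an ergodic joining of $(F^k,\mu^0\times\beta)$ and $(g^k,\nu^0)$. Hence, for each $\eta>0$, these systems admit an isomorphism $\Phi^0$ with
\[
\int\dist(\Phi^0(x,w),x)\,d(\mu^0\times\beta)\le\int\dist\,d\lambda+\eta.
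\]
Define $\Phi=g^i\circ\Phi^0\circ F^{-i}$ on the piece $F^i_*(\mu^0\times\beta)$, for $0\le i<k$. The pieces are mutually singular on both sides, so $\Phi$ is an isomorphism from $(F,\mu\times\beta)$ to $(g,\nu)$. From $\dist(g^iy,f^ix)\le\Upsilon^i\dist(y,x)+\dist(g^ix,f^ix)$ we get
\[
\int\dist(\Phi(x,w),x)\,d(\mu\times\beta)\le\delta+\Upsilon^k\eta .
\]
The law of $(x,\Phi(x,w))$ is a joining of $(f,\mu)$ and $(g,\nu)$, so the first claim follows by letting $\eta\to0$. The second follows from Markov's inequality, with $\eta$ small.
\end{proof}

\section{Stability at typical parameters}\label{sec:typical}

\subsection{Large sets}

We treat the two main theorems together. In the setting of Theorem~\ref{thm:generic}, \emph{negligible} means meagre, and a set is \emph{large at $t_0$} if it is a neighborhood of $t_0$. In the setting of Theorem~\ref{thm:ae}, \emph{negligible} means Lebesgue null, and a set is \emph{large at $t_0$} if it is measurable, contains $t_0$, and has density one at $t_0$. Finite intersections of sets that are large at $t_0$ are large at $t_0$.

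\begin{lemma}\label{lem:large}
\begin{enumerate}
\item[(i)] A closed set $F\subset T$ is large at all of its points outside a negligible set.
\item[(ii)] If $A_1,A_2,\dots$ are large at $t_0$, there is $A\subset A_1$, large at $t_0$, such that for each $i$ all points of $A$ close enough to $t_0$ lie in $A_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first setting, the boundary of $F$ is nowhere dense, and we can take $A=A_1$. In the second, (i) is Lebesgue's density theorem. For (ii), we may assume that the $A_i$ decrease. Choose $r_i\downarrow0$ such that the complement of $A_i$ has relative measure less than $2^{-i}$ in every ball $B(t_0,r)$ with $r\le r_i$. Then take
\[
A=\{t_0\}\cup\bigcup_iA_i\cap\big(B(t_0,r_i)\setminus B(t_0,r_{i+1})\big).
\]
Its complement has relative measure at most $2^{1-i}$ in $B(t_0,r)$ for $r\le r_i$.
\end{proof}

\subsection{The Bernoulli case}

Fix a countable base of open sets for the space of probabilities on $M$. Fix also a countable collection of closed balls whose interiors form a base of $M$. Given $\omega$ and such a ball $B$ with $\diam B\le\rho(\omega)$, put
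\[
Z_n(g)=\bigcup_{i=0}^ng^{-i}\bigcup_{x\in Q(g)}W^s_\loc(g,x),\qquad g\in\D_\Upsilon .
\]
By (P1) and (P2), the set $\{(g,y):y\in Z_n(g)\}$ is compact. So an open set that contains $Z_n(g)$ also contains $Z_n(g')$ for $g'$ near $g$. In particular, $g\mapsto m(Z_n(g))$ is upper semi-continuous.

\begin{proposition}\label{prop:bernoulli}
Let $(g_t)_{t\in T}$ be a family. The following holds for all $t_0$ outside a negligible set. For each Bernoulli hyperbolic SRB measure $\mu$ of $g_{t_0}$, there are $\omega$, a ball $B$ from the collection, and a set $A$ large at $t_0$ such that:
\begin{itemize}
\item for $t\in A$, we have $g_t\in\D_\Upsilon$, and $g_t$ has a unique hyperbolic SRB measure $\mu_t$ that charges $Q(g_t)$;
\item $\mu_t$ is Bernoulli, and $\mu_{t_0}=\mu$;
\item properties {\rm(a)} and {\rm(b)} of Definition~\ref{def:stable} hold as $t\to t_0$ in $A$.
\end{itemize}
\end{proposition}

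\begin{proof}
\emph{Step 1: the exceptional set.}
Take $\omega$ and $B$ as above, an integer $J\ge1$, a rational $c\in(0,1)$, a basic open set $O$ of probabilities, and $q=(q_1,\dots,q_d)\in\mathbb Q^d$. Let $F(\omega,B,J,c,O,q)$ be the \emph{closure} of the set of $t$ for which $g_t$ lies in $\D_\Upsilon$ and has a hyperbolic SRB measure $\nu$ with
\begin{equation}\label{eq:conditions}
\nu\in O,\qquad S_l(g_t,\nu)>q_l\ \ (1\le l\le d),\qquad \nu(Q_j(g_t))>c\ \ (j=J,J+1).
\end{equation}
For $n\ge0$ and rational $v$, consider also the closed set
\[
G(\omega,B,n,v)=\{t:g_t\in\D_\Upsilon,\ m(Z_n(g_t))\ge v\}.
\]
These are countably many closed sets. By Lemma~\ref{lem:large}(i), for $t_0$ outside a negligible set, each of them that contains $t_0$ is large at $t_0$. Fix such a $t_0$ and write $g=g_{t_0}$.

\smallskip
\emph{Step 2: the continuation.}
Let $\mu$ be a Bernoulli hyperbolic SRB measure of $g$. Choose $\omega$ and $B$ with $g\in\D_\Upsilon$ and $\mu(Q(g))>0$. Since $\mu$ is mixing, there are $J$ and a rational $c\in(0,1)$ with $\mu(Q_j(g))>c$ for $j=J,J+1$. These choices stay fixed.

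For $i\ge1$, choose a basic open set $O_i\ni\mu$ of diameter less than $1/i$, and $q^i\in\mathbb Q^d$ with $S_l(g,\mu)-1/i<q^i_l<S_l(g,\mu)$ for all $l$. The set $F_i=F(\omega,B,J,c,O_i,q^i)$ contains $t_0$, so it is large at $t_0$. The same holds for $G(\omega,B,n,v)$ whenever $v\le m(Z_n(g))$. Lemma~\ref{lem:large}(ii) gives a set $A\subset F_1$, large at $t_0$, whose points near $t_0$ lie in any given $F_i$, and such that
\begin{equation}\label{eq:Zlower}
\liminf_{A\ni t\to t_0}m(Z_n(g_t))\ge m(Z_n(g))\qquad\text{for every }n.
\end{equation}

Let $t\in F_i$. Then $t$ is a limit of parameters that carry SRB measures satisfying \eqref{eq:conditions}, and $g_t\in\D_\Upsilon$. Let $\nu_{t,i}$ be a limit point of these measures. It is $g_t$-invariant. Upper semi-continuity of $S_l$ and Proposition~\ref{prop:component} give
\begin{equation}\label{eq:nu}
\nu_{t,i}\in\overline{O_i},\qquad S_l(g_t,\nu_{t,i})\ge q^i_l,\qquad \nu_{t,i}\ge c\,\mu_t .
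\end{equation}
Here $\mu_t$ is the unique hyperbolic SRB measure of $g_t$ that charges $Q(g_t)$. It is Bernoulli and does not depend on $i$. By uniqueness, $\mu_{t_0}=\mu$.

\smallskip
\emph{Step 3: property {\rm(a)}.}
Let $t_n\to t_0$ in $A$, and choose $i_n\to\infty$ with $t_n\in F_{i_n}$. By \eqref{eq:nu} we can write
\[
\nu_{t_n,i_n}=c\,\mu_{t_n}+(1-c)\,\nu'_n,
\]
where $\nu'_n$ is a $g_{t_n}$-invariant probability. The left side converges to $\mu$. Limit points of $\mu_{t_n}$ and of $\nu_n'$ are $g$-invariant, and $\mu$ is an extreme point of the set of $g$-invariant probabilities. Hence both sequences converge to $\mu$.

By upper semi-continuity, the upper limits of $S_l(g_{t_n},\mu_{t_n})$ and of $S_l(g_{t_n},\nu_n')$ are at most $S_l(g,\mu)$. On the other hand, \eqref{eq:nu} gives
\[
c\,S_l(g_{t_n},\mu_{t_n})+(1-c)\,S_l(g_{t_n},\nu'_n)\ge S_l(g,\mu)-1/i_n.
\]
Since $c>0$ is fixed, $S_l(g_{t_n},\mu_{t_n})\to S_l(g,\mu)$ for every $l$. So all the exponents converge, and by (S1) so does the entropy.

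\smallskip
\emph{Step 4: property {\rm(b)}.}
Fix $n$ and $\eta>0$. Take an open set $U\supset Z_n(g)$ with $m(U\setminus Z_n(g))<\eta$. For $t\in A$ near $t_0$ we have $Z_n(g_t)\subset U$ and, by \eqref{eq:Zlower}, $m(Z_n(g_t))>m(Z_n(g))-\eta$. Hence $m(Z_n(g)\setminus Z_n(g_t))<2\eta$. By Lemma~\ref{lem:hopf} and the invariance of basins, $Z_n(g_t)\subset B(\mu_t)$ modulo volume zero. Therefore
\[
m\big(Z_n(g)\setminus B(\mu_t)\big)\to0\qquad\text{for every }n.
\]
Finally, $\mu$-almost every point satisfies (P3) and visits $Q(g)$ infinitely often. The set $W^s(x)$ of such a point lies in the increasing union $\bigcup_nZ_n(g)$. So this union contains $B^s(\mu)$ modulo volume zero, and (b) follows.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:generic} and of the stability in Theorem~\ref{thm:ae}]
Apply Proposition~\ref{prop:bernoulli} to each of the families $(f_t^k)_{t\in T}$, $k\ge1$. Let $t_0$ lie outside all the exceptional sets, and write $f=f_{t_0}$. Let $\mu$ be a hyperbolic SRB measure of $f$, with period $k$ and a piece $\mu^0$. The proposition gives a set $A$ large at $t_0$ and Bernoulli continuations $\mu^0_t$ of $\mu^0$ for $f_t^k$. Put
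\begin{equation}\label{eq:average}
\mu_t=\frac1k\sum_{i<k}(f_t^i)_*\mu^0_t .
\end{equation}
This is a hyperbolic SRB measure of $f_t$. The $k$ summands are ergodic for $f_t^k$ and converge to the distinct measures $f^i_*\mu^0$. After intersecting $A$ with a neighborhood of $t_0$, they are distinct, hence mutually singular. So $\mu_t$ has period $k$.

The entropy and the exponents of $\mu_t$ are those of $(f_t^k,\mu_t^0)$ divided by $k$. This gives (a).

For (b), let $E$ be the stable basin of $\mu^0$ for $f^k$, and let $E_t$ be the basin of $\mu_t^0$ for $f_t^k$. Modulo volume zero,
\[
B^s(\mu)\subset\bigcup_{i<k}f^{-i}E,\qquad B(\mu_t)\supset\bigcup_{i<k}f_t^{-i}E_t .
\]
We know that $m(E\setminus E_t)\to0$, and the Jacobians of $f_t^{\pm i}$ are uniformly bounded near $t_0$. Also $m(f^{-i}E\,\triangle\,f_t^{-i}E)\to0$, as one sees by approximating $1_E$ in $L^1(m)$ by continuous functions. This gives (b).

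Finally, $\mu^0$ is Bernoulli and satisfies $h=\Lambda$ for $f^k$. Theorem~\ref{thm:criterion}(ii) gives $\dbar((f_t^k,\mu^0_t),(f^k,\mu^0))\to0$. Then (c) follows from Lemma~\ref{lem:congruence}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:twosided}]
Fix $k$, $\omega$ and $B$. Consider the set of pairs $(t,\nu)$ such that $f_t^k\in\D_\Upsilon$, the measure $\nu$ is invariant and ergodic for $f_t^k$, $h(f_t^k,\nu)=\Lambda(f_t^k,\nu)$, and $\nu(Q(f_t^k))>0$. Each condition is Borel. For the entropy, this is seen by computing it along a fixed sequence of finite partitions whose diameters tend to zero.

By (S1), each such $\nu$ is a hyperbolic SRB measure of $f_t^k$. By Lemma~\ref{lem:hopf}, there is at most one for each $t$. The Lusin--Suslin theorem \cite[Theorem 15.1]{Ke} shows that the set $T'$ of such parameters is Borel, and that $t\mapsto\nu=:\mu_t^0$ is Borel on $T'$. Define $\mu_t$ by \eqref{eq:average}. Then $\{(t,x):t\in T',\ x\in B(\mu_t)\}$ is Borel. So the map
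\[
T\to L^1(m),\qquad t\mapsto1_{B(\mu_t)}\ \text{ on }T',\qquad t\mapsto0\ \text{ elsewhere},
\]
is measurable, with values in a separable space. By Lusin's theorem and the density theorem, at almost every $t_0$ it is continuous along a set of density one.

Remove the corresponding null sets for all the countably many triples $(k,\omega,B)$. The continuation constructed above equals $\mu_t$ for one of these triples. Intersecting $A$ with the corresponding set of density one gives \eqref{eq:twosided}.
\end{proof}

\section{Applications and examples}\label{sec:proofs}

\subsection{Metric stability under all perturbations}

\begin{proof}[Proof of Proposition~\ref{prop:palis}]
List the measures in the statement as $\mu^1,\mu^2,\dots$. Their basins are disjoint, so the hypothesis gives $B(\mu^i)=B^s(\mu^i)$ modulo volume zero for each SRB measure in the list. A hyperbolic sink also has a continuation, which for $t$ near $t_0$ attracts any given compact subset of the original basin. Thus $m(B(\mu^i)\setminus B(\mu^i_t))\to0$ for every $i$.

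Fix $i$ and $\eta>0$. Choose $n\ge i$ with $\sum_{j\le n}m(B(\mu^j))>1-\eta$. For $t$ near $t_0$ the measures $\mu^1_t,\dots,\mu^n_t$ are distinct, so their basins are disjoint. Hence
\[
m\big(B(\mu^i_t)\setminus B(\mu^i)\big)\le\eta+\sum_{j\le n,\ j\ne i}m\big(B(\mu^j)\setminus B(\mu^j_t)\big),
\]
and the sum tends to $0$.
\end{proof}

\subsection{Conservative diffeomorphisms}

\begin{proof}[Proof of Proposition~\ref{prop:cons}]
Let $\mu=m_C$. Then $C\subset B^s(\mu)$ modulo volume zero. Put $C_t=B(\mu_t)$, so that $m(C\setminus C_t)\to0$ by (b). The set $C_t$ is invariant and has positive volume. All its points have the time averages of $\mu_t$, so $m_{C_t}=\mu_t$. Thus $C_t$ is an ergodic component.

Given $0<\eta<m(C)$, take a continuous $\varphi:M\to[0,1]$ with $\|\varphi-1_C\|_{L^1(m)}<\eta$. Then
\[
\frac{m(C)+\eta}{m(C_t)}\ge\int\varphi\,d\mu_t\longrightarrow\int\varphi\,d\mu\ge1-\frac{\eta}{m(C)} .
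\]
Letting $\eta\to0$ gives $\limsup m(C_t)\le m(C)$. Hence $m(C_t\triangle C)\to0$.
\end{proof}

\subsection{H\'enon maps}

\begin{proof}[Proof of Proposition~\ref{prop:henon}]
By isotopy extension, $T$ is covered by countably many open sets on each of which the embeddings $H_{a,b}|_D$ extend to a smooth family of diffeomorphisms of the sphere. Apply Theorem~\ref{thm:ae} to these families. An invariant measure $\mu$ in $D$ is carried by $\operatorname{int}D$. So its continuation charges $D$ for nearby parameters. The continuation is ergodic and $D$ is forward invariant, so it is carried by $D$. It is therefore a hyperbolic SRB measure of the H\'enon map itself. Forward orbits of points of $D$ do not depend on the extension, so neither do the parts of the basins in $D$.
\end{proof}

\subsection{Toral automorphisms and dominated splittings}

\begin{proof}[Proof of Proposition~\ref{prop:dom}]
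Volume satisfies $h=\Lambda$ by Pesin's formula \cite{Pe}. So the equivalence is Theorem~\ref{thm:criterion}(ii).

A dominated splitting has a continuation $E_n\oplus F_n$ for $f_n$, and $E_n\to E$ uniformly. The assumption on the exponents gives
\[
\Lambda(f_n,m)\ge\int\log\big|\det Df_n|_{E_n}\big|\,dm\longrightarrow\int\log\big|\det Df|_E\big|\,dm=\Lambda(f,m).
\]
With upper semi-continuity, this yields $h(f_n,m)\to h(f,m)$.

An ergodic toral automorphism is Bernoulli \cite{Ka}. Take for $E$ the sum of its generalized eigenspaces for eigenvalues of modulus greater than $1$, and for $F$ the sum of the others.
\end{proof}

\end{document}
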